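\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{The metric Ramsey problem for $\ell_p$ below distortion two}
\author{Claude}
\date{Autonomous unpublished manuscript}

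\begin{document}

\begin{abstract}
We prove that for every $2<p<\infty$ the metric Ramsey problem for $\ell_p$ has a phase transition at distortion $2$, answering a question of Bartal, Linial, Mendel and Naor. We also obtain matching bounds as the distortion approaches $2$ from below, using a sharp inequality for moments of the distance between weakly dependent random vectors.
\end{abstract}

\maketitle

\section{Introduction}

All probability spaces in this paper are finite, so no measurability issues arise. The space $\ell_p$ is over the real scalars, and $\log$ is the natural logarithm. The symbols $\lesssim,\gtrsim,\asymp$ hide positive constant factors that depend only on the parameters in their subscripts. For a finite metric space $(\MM,d)$, let $\cc_p(\MM)$ be the infimum over those $D\ge 1$ for which some $f:\MM\to\ell_p$ satisfies $d(x,y)/D\le\|f(x)-f(y)\|_p\le d(x,y)$ for all $x,y\in\MM$.

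How large a part of an arbitrary metric space can be embedded into $\ell_p$ with a prescribed distortion? Write $\RR_p(\alpha,n)$ for the largest $k$ such that every $n$-point metric space has a $k$-point subset $S$ with $\cc_p(S)\le\alpha$. When $1\le p\le 2$, this quantity is logarithmic in $n$ for $1<\alpha<2$ and is at least a power of $n$ for $\alpha>2$. Bartal, Linial, Mendel and Naor~\cite{BLMNb} asked whether the same phase transition occurs when $p>2$. We show that it does. To state the bounds, denote
$$
K_p\eqdef\frac{p^2}{(p-2)^2}\qquad\mathrm{and}\qquad m_p\eqdef\sqrt{1-2^{2-p}}.
$$
Both of these are bounded above and below by positive universal constants when $p\ge 3$.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that for all $2<p<\infty$, all $\e,\delta\in(0,1)$ and all $n\ge 2$,
\begin{equation}\label{eq:upper}
\RR_p(2-\delta,n)\le(2+\e)\log_2n+\left(\frac{CK_p}{\e^6\delta}\right)^p.
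\end{equation}
Consequently, $\RR_p(\alpha,n)\asymp_{p,\alpha}\log n$ for every $\alpha\in(1,2)$. Furthermore, if $n$ is large enough in terms of $p$, then
\begin{equation}\label{eq:window}
\frac{(\log\log n)^3}{\log n}\le\delta\le\frac12\implies \RR_p(2-\delta,n)\asymp_p\log n+\delta^{-p}.
\end{equation}
\end{theorem}

Thus, logarithmic growth ends exactly when $\delta$ drops below the order of $(\log n)^{-1/p}$. We do not determine $\RR_p(\alpha,n)$ at the single value $\alpha=2$.

\subsection{Geometric background}
Bourgain, Figiel and Milman~\cite{BFM86} introduced this problem as a metric version of Dvoretzky's theorem, and proved that $\RR_2(\alpha,n)\gtrsim_\alpha\log n$ for every $\alpha>1$. The phase transition in Hilbert space was found in~\cite{BLMNa}: for $\alpha<2$ one has $\RR_2(\alpha,n)\lesssim_\alpha\log n$, and for $\alpha>2$ one has $\RR_2(\alpha,n)\ge n^{c(\alpha)}$ with $c(\alpha)>0$. Finite subsets of $\ell_2$ embed isometrically into $\ell_p$, so $\RR_p\ge\RR_2$ and both lower bounds hold for all $p$.

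The upper bound is the difficulty. In~\cite{BLMNb} it was extended to $1\le p<2$, while for $p>2$ it was obtained only below distortion $2^{2/p}$, in the form
$$
\RR_p\big(2^{2/p}-\delta,n\big)\le e^{O(1/(p\delta)^2)}\log n.
$$
The remaining range was posed there as an open problem, and we know of no later progress on it. Note that $2^{2/p}\to1$ as $p\to\infty$.

A graph determines a \emph{$\{1,2\}$-metric}, in which adjacent vertices are at distance $1$ and all other pairs of distinct vertices are at distance $2$. The obstruction used in~\cite{BLMNb} is the $\{1,2\}$-metric of the complete bipartite graph $\mathsf K_{n,n}$. It cannot give more, because $\cc_p(\mathsf K_{n,n})\to2^{2/p}$ when $p>2$, as shown in~\cite{BLMNb}. The next theorem identifies the worst case.

\begin{theorem}\label{thm:aspect}
Suppose that $2<p<\infty$ and $n\ge2$. Every $n$-point metric space $\MM$ whose nonzero distances lie in $[1,2]$ satisfies
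$$
\cc_p(\MM)\le2-\frac{m_p}{4}\,n^{-1/p}.
$$
On the other hand, there is an $n$-point $\{1,2\}$-metric space $\MM$ with $\cc_p(\MM)\ge2-3^9K_p\,n^{-1/p}$.
\end{theorem}

For $1\le p\le2$, the largest $\ell_p$ distortion of an $n$-point $\{1,2\}$-metric is $2-\Theta(1/n)$ by~\cite{BLMNb}. So the exponent of $n$ in the error term jumps from $-1$ to $-\frac12$ as $p$ crosses $2$. A compactness argument, which we give in Remark~\ref{rem:stable}, also shows that the distortion tends to $2$. That suffices to locate the phase transition, but it yields none of the above quantitative bounds.

\subsection{Probabilistic discussion}
The estimate on $\cc_p(\mathsf K_{n,n})$ comes from a roundness inequality. If $p\ge2$ and $X,X',Y,Y'$ are independent $\ell_p$-valued random vectors, with $X'$ a copy of $X$ and $Y'$ a copy of $Y$, then
\begin{equation}\label{eq:roundness}
\E\left[\|X-X'\|_p^p\right]+\E\left[\|Y-Y'\|_p^p\right]\le2^{p-1}\E\left[\|X-Y\|_p^p\right].
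\end{equation}
This is due to~\cite{BLMNb}. Naor and Oleszkiewicz~\cite{NO} placed it in a family of inequalities for moments of the distance between independent random vectors. The constant $2^{p-1}$ is optimal, and it is what causes the barrier at $2^{2/p}$.

We compare $\E[\|X-Y\|_p^p]$ with a different quantity, namely the same moment under a weakly dependent coupling of $X$ and $Y$. The constant in this comparison tends to $1$. Recall that the maximal correlation of a pair $(X^*,Y^*)$ is the least $\lambda\ge0$ such that $|\mathrm{Cov}(\f(X^*),\psi(Y^*))|^2\le\lambda^2\,\mathrm{Var}(\f(X^*))\,\mathrm{Var}(\psi(Y^*))$ for all real-valued functions $\f,\psi$.

\begin{theorem}\label{thm:coupling}
Fix $2<p<\infty$. Let $X,Y$ be independent $\ell_p$-valued random vectors, and let $(X^*,Y^*)$ be a coupling of their laws with maximal correlation $\lambda$. Assume that $\Pr[X^*=x,Y^*=y]\le2\Pr[X=x]\Pr[Y=y]$ for all $x,y$. Then
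\begin{equation}\label{eq:coupling}
\left|\E\left[\|X^*-Y^*\|_p^p\right]-\E\left[\|X-Y\|_p^p\right]\right|\lesssim_p\lambda^{2/p}\,\E\left[\|X-Y\|_p^p\right].
\end{equation}
The exponent $2/p$ cannot be increased, even for real-valued random variables.
\end{theorem}

\begin{question}
Inequality~\eqref{eq:roundness} also holds in the Schatten class $\mathsf S_p$, by~\cite[Theorem~1.5]{NO}, but Theorem~\ref{thm:aspect} does not. In Remark~\ref{rem:schatten} we show that for $p>2$ the supremal distortion in $\mathsf S_p$ of a finite $\{1,2\}$-metric lies between $2^{2/p}$ and $2^{1/2+1/p}$. What is its value, and where is the phase transition of the metric Ramsey problem for $\mathsf S_p$?
\end{question}

\subsection{Interpolation}
The method of~\cite{NO} is to view a moment inequality for $X-Y$ as a bound on an operator over a product probability space, and to interpolate between an exact Hilbertian estimate and a trivial one. We follow this scheme, with two changes. The operator is now given by an arbitrary bounded kernel with small norm on $L_2$. Also, it acts on the level sets of $X$ and $Y$ instead of on the vectors themselves, which lets us treat signed averages of $\|X-Y\|_p^p$. The outcome is the following theorem, from which all of our nonembeddability estimates are derived.

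\begin{theorem}\label{thm:interpolation}
Fix $2<p<\infty$ and $0<\eta\le3^{-8}$. Let $(\XX,\mu)$ and $(\YY,\nu)$ be probability spaces. Suppose that $h:\XX\times\YY\to[-1,1]$ satisfies
\begin{equation}\label{eq:spectral}
\forall\,\f:\XX\to\R,\ \ \forall\,\psi:\YY\to\R,\qquad\left|\iint h(x,y)\f(x)\psi(y)\ud\mu(x)\ud\nu(y)\right|\le\eta^{p/2}\|\f\|_{L_2(\mu)}\|\psi\|_{L_2(\nu)}.
\end{equation}
Then for every $f:\XX\to\ell_p$, every $g:\YY\to\ell_p$ and every $a,b\in\ell_p$,
\begin{multline}\label{eq:key}
\left|\iint h(x,y)\Big(\|f(x)-g(y)\|_p^p-\|f(x)-b\|_p^p-\|a-g(y)\|_p^p+\|a-b\|_p^p\Big)\ud\mu(x)\ud\nu(y)\right|\\
\le88K_p\,p\eta(1+2\eta)^p\left(\int\|f-b\|_p^p\ud\mu+\int\|a-g\|_p^p\ud\nu+\|a-b\|_p^p\right).
\end{multline}
\end{theorem}

Allowing two centers $a,b$ is important for the dependence on $p$. With a single center, bounding the right hand side by $\E[\|X-Y\|_p^p]$ would cost a factor exponential in $p$; see~\cite[Remark~2.1]{NO}.

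\begin{proof}[Proof of Theorem~\ref{thm:coupling} assuming Theorem~\ref{thm:interpolation}]
Let $\mu,\nu$ be the laws of $X,Y$, and let $1+h$ be the density of the law of $(X^*,Y^*)$ with respect to $\mu\times\nu$. Then $|h|\le1$, and~\eqref{eq:spectral} holds with $\eta=\lambda^{2/p}$. If $\eta=0$ or $\eta>3^{-8}$, then~\eqref{eq:coupling} is immediate. Otherwise, apply~\eqref{eq:key} with $f,g$ the identity maps, $a=\E[X]$ and $b=\E[Y]$. The integral of $h$ in either variable vanishes, so the left hand sides of~\eqref{eq:key} and~\eqref{eq:coupling} coincide. As in the proof of~\cite[Theorem~1.1]{NO}, Jensen's inequality bounds each of the three terms on the right of~\eqref{eq:key} by $\E[\|X-Y\|_p^p]$.

For sharpness, fix $\e\in(0,\frac12)$ and put $t=\e^{-1/p}$. Let $X$ equal $t$ with probability $\e$ and $0$ otherwise, and let $Y$ be a symmetric sign. Couple them so that $Y^*=-1$ whenever $X^*=t$. The density is at most $2$, and $\lambda^2=\e/(1-\e)$. We have $\E[|X-Y|^p]\le1+2^p$, while the left hand side of~\eqref{eq:coupling} equals $\frac\e2((t+1)^p-(t-1)^p)\ge p\e^{1/p}$.
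\end{proof}

The proof of Theorem~\ref{thm:interpolation} starts from the formula behind Hoeffding's covariance identity (see~\cite[Lemma~2]{Leh66}). The rate $\delta^{-p}$ has a linear counterpart in the shattering dimension of bounded functionals on $\ell_p$; see~\cite{Gur01}. The use of random graphs for upper bounds on $\RR_p$ goes back to~\cite{BFM86}.

\section{Proof of Theorem~\ref{thm:interpolation} and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:interpolation}]
By summing over coordinates, it suffices to treat real-valued $f,g,a,b$. The last factor in~\eqref{eq:key} may be assumed to be nonzero, and by homogeneity we take it to be $1$. Put
$$
U\eqdef\max\{|f-b|,|a-b|\},\qquad V\eqdef\max\{|g-a|,|a-b|\},
$$
and let $F(u)=\mu(U\ge u)$ and $G(v)=\nu(V\ge v)$. Then $|a-b|\le1$, and the $p$th moments of $U$ and $V$ are at most $1$. Hence,
\begin{equation}\label{eq:tails}
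\int_0^\infty u^{p-1}F(u)\ud u\le\frac1p\qquad\mathrm{and}\qquad\forall\,u>0,\quad F(u)\le\max\{u,1\}^{-p},
\end{equation}
and the same holds for $G$.

Let $B(\f,\psi)$ be the bilinear form in~\eqref{eq:spectral}. Its norm is at most $1$ on $L_1(\mu)\times L_1(\nu)$ and at most $\eta^{p/2}$ on $L_2(\mu)\times L_2(\nu)$. By the Riesz--Thorin theorem,
\begin{equation}\label{eq:RT}
0\le s\le\frac p2\quad\mathrm{and}\quad\frac1r=1-\frac sp\implies|B(\f,\psi)|\le\eta^s\|\f\|_{L_r(\mu)}\|\psi\|_{L_r(\nu)}.
\end{equation}
We will only use~\eqref{eq:RT} for $\{-1,0,1\}$-valued functions, for which it is a weighted geometric mean of the two endpoint bounds.

Write $q=p-2>0$. For all $y,z\in\R$ we have
\begin{equation}\label{eq:mixed}
|y-z|^p-|y-b|^p-|a-z|^p+|a-b|^p=-p(p-1)\int_a^y\int_b^z|\sigma-\tau|^q\ud\tau\ud\sigma.
\end{equation}
For $u\in\R$, let $\f_u(x)$ equal $1$ if $a<b+u<f(x)$, equal $-1$ if $f(x)<b+u<a$, and equal $0$ otherwise. If $\f_u(x)\ne0$, then $|u|\le U(x)$. So the support of $\f_u$ has measure at most $F(|u|)$. Define $\psi_v(y)$ in the same way, according to whether $a+v$ lies between $b$ and $g(y)$. Its support has measure at most $G(|v|)$. Substituting $\sigma=b+u$ and $\tau=a+v$ in~\eqref{eq:mixed}, we see that the left hand side of~\eqref{eq:key} equals
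$$
p(p-1)\left|\iint_{\R^2}|u-v+b-a|^qB(\f_u,\psi_v)\ud u\ud v\right|.
$$
By~\eqref{eq:RT}, this is at most
\begin{equation}\label{eq:reduction}
4p^2\iint_{(0,\infty)^2}J(u,v)\ud u\ud v,\qquad\mathrm{where}\qquad J(u,v)\eqdef(u+v+1)^q\min_{0\le s\le p/2}\eta^s\big(F(u)G(v)\big)^{1-s/p}.
\end{equation}

By symmetry, it is enough to estimate the integral over $\{u\ge v\}$. Put $w=w(v)=\max\{v,1\}$. On this region,
$$
u+v+1\le u+2w,\qquad G(v)\le w^{-p},\qquad F(u)\le\max\{u,w\}^{-p}.
$$
We use two different values of $s$, according to the size of $u/w$.

If $u\ge w/\eta$, take $s=0$. Here $(u+2w)^q\le(1+2\eta)^qu^{p-1}\eta/w$, so~\eqref{eq:tails} gives
\begin{equation}\label{eq:far}
\int_0^\infty\int_{w/\eta}^\infty J(u,v)\ud u\ud v\le\frac{\eta(1+2\eta)^q}{p}\int_0^\infty\frac{\ud v}{w^{p+1}}\le\frac2p\,\eta(1+2\eta)^q.
\end{equation}

If $v\le u\le w/\eta$, take $s=1+q/4$, which is less than $p/2$. Write $u=wt$ and $\rho=\max\{t,1\}\in[1,1/\eta]$. Since $p-s=1+3q/4$,
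$$
J(u,v)\le w^q(\rho+2)^q\eta^{1+q/4}(w^2\rho)^{-1-3q/4}=\frac{\eta}{w^{1+p/2}\rho}\left((\eta\rho)^{1/4}\Big(1+\frac2\rho\Big)\right)^q.
$$
The quantity $(\eta\rho)^{1/8}(1+2/\rho)$ is a convex function of $\log\rho$. On $[1,1/\eta]$ it is therefore at most $\max\{3\eta^{1/8},1+2\eta\}=1+2\eta$. Also,
$$
\int_0^{1/\eta}\frac{(\eta\rho)^{q/8}}{\rho}\ud t\le\eta^{q/8}+\frac8q\le3^{-q}+\frac8q\le\frac9q\qquad\mathrm{and}\qquad\int_0^\infty\frac{\ud v}{w^{p/2}}=\frac pq.
$$
As $\mathrm du=w\ud t$, it follows that
\begin{equation}\label{eq:near}
\int_0^\infty\int_v^{w/\eta}J(u,v)\ud u\ud v\le\frac{9p}{q^2}\,\eta(1+2\eta)^q.
\end{equation}
The sum of~\eqref{eq:far} and~\eqref{eq:near} is at most $11pq^{-2}\eta(1+2\eta)^p$. So~\eqref{eq:reduction} is at most $88p^3q^{-2}\eta(1+2\eta)^p$, as required.
\end{proof}

Theorem~\ref{thm:interpolation} implies that a pattern of short and long distances with small spectral norm forces distortion close to $2$.

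\begin{lemma}\label{lem:obstruction}
Fix $2<p<\infty$ and $\gamma,\eta>0$. Let $h=(h_{ij})$ be a $k\times k$ matrix with entries in $\{-1,0,1\}$. Assume that it has at least $\gamma k^2$ nonzero entries, that the sum of its entries is nonnegative, and that its spectral norm is at most $k\eta^{p/2}$. Suppose that a finite metric space $(\MM,d)$ contains points $a,b,x_1,\ldots,x_k,y_1,\ldots,y_k$, not necessarily distinct, such that for all $i,j$,
$$
d(a,b),\,d(x_i,b),\,d(a,y_j)\le1,\qquad h_{ij}=-1\implies d(x_i,y_j)\le1,\qquad h_{ij}=1\implies d(x_i,y_j)\ge2.
$$
Then $\cc_p(\MM)\ge2-3^8K_p\eta/\gamma$.
\end{lemma}

\begin{proof}
Since $\gamma\le1\le K_p$, there is nothing to prove if $\eta>3^{-8}$. Assume otherwise, and consider an embedding of $\MM$ into $\ell_p$ that is $1$-Lipschitz and contracts distances by a factor of at most $D<2$. Identify points with their images, and put $L=2/D$. At least $\gamma k^2/2$ entries of $h$ equal $1$, and no more entries equal $-1$ than equal $1$. Thus,
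$$
\frac1{k^2}\sum_{i,j=1}^kh_{ij}\|x_i-y_j\|_p^p\ge\frac\gamma2(L^p-1).
$$

Condition~\eqref{eq:spectral} holds for the uniform measure on $\{1,\ldots,k\}$. Each of $\|x_i-b\|_p^p$, $\|a-y_j\|_p^p$ and $\|a-b\|_p^p$ is at most $1$ and depends on at most one index. So, by~\eqref{eq:spectral}, the average of each against $h$ has absolute value at most $\eta^{p/2}\le\eta$. Now~\eqref{eq:key} gives
$$
\frac\gamma2(L^p-1)\le3\eta+264K_p\,p\eta(1+2\eta)^p\le267K_p\,p\eta(1+2\eta)^p.
$$
With $A=534K_p/\gamma$, we get $L^p\le(1+2\eta)^p(1+Ap\eta)\le(1+2\eta)^p(1+A\eta)^p$. Hence $D=2/L\ge2-2(A+2)\eta$, which implies the assertion.
\end{proof}

For the opposite direction we use biased signs. When $p>2$, the bias can be chosen so that independent copies are as far apart in $L_p$ as disjointly supported functions, although their mean is nonzero. A related two-point computation appears in the proof of~\cite[Proposition~2.2]{NO}.

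\begin{proposition}\label{prop:embedding}
Fix $2<p<\infty$ and $n\ge2$, and put $\tau=\frac14m_pn^{-1/p}$. Every $n$-point metric space whose nonzero distances lie in $[1,1+\tau]$ embeds isometrically into $\ell_p$. Consequently, if $\Phi\ge2$ and the nonzero distances of an $n$-point metric space $\MM$ lie in $[1,\Phi]$, then $\cc_p(\MM)\le\Phi/(1+\tau)$.
\end{proposition}

\begin{proof}
Let $\beta=(1-m_p)/2$, so that $\beta(1-\beta)=2^{-p}$. Let $\xi_1,\ldots,\xi_n$ be independent, with $\Pr[\xi_i=-1]=\beta$ and $\Pr[\xi_i=1]=1-\beta$. Then
\begin{equation}\label{eq:isotropic}
i\ne j\implies\E\left[|\xi_i-\xi_j|^p\right]=2=\E\left[|\xi_i|^p\right]+\E\left[|\xi_j|^p\right].
\end{equation}
Put $t=n^{-1/p}$ and $\kappa=\E[|1+t\xi_1|^p]-1-t^p$. We have $(1+t)^p+(1-t)^p\ge2+2t^p$ and $(1+t)^p-1\ge2t^p$. Therefore,
\begin{equation}\label{eq:kappa}
\kappa=m_p(1+t)^p+\beta\big((1+t)^p+(1-t)^p\big)-1-t^p\ge m_p\big((1+t)^p-1-t^p\big)\ge\frac{m_p}2\big((1+t)^p-1\big).
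\end{equation}

Fix a graph on $\{1,\ldots,n\}$, and write $i\sim j$ for adjacency. For every vertex $k$, let $Z_k(k)=-1$, let $Z_k(i)=t\xi_i$ if $i\sim k$, and let $Z_k(i)=0$ otherwise. By~\eqref{eq:isotropic}, for $i\ne j$ we have
$$
\E\left[|Z_k(i)-Z_k(j)|^p\right]=\E\left[|Z_k(i)|^p\right]+\E\left[|Z_k(j)|^p\right]+\kappa\mathbf 1_{\{i\sim j\}}\mathbf 1_{\{k\in\{i,j\}\}}.
$$
Summing over $k$, we obtain $n$ points of $\ell_p$ for which the $p$th powers of the distances are $w_i+w_j+2\kappa\mathbf 1_{\{i\sim j\}}$, where $w_i=1+t^p\deg(i)\le2$. Give the $i$th point an extra coordinate of its own, with value $(2-w_i)^{1/p}$. The $p$th powers of the distances become $4+2\kappa\mathbf 1_{\{i\sim j\}}$.

The arrays $(\|z_i-z_j\|_p^p)_{i<j}$ with $z_1,\ldots,z_n\in\ell_p$ form a convex cone, as one sees by concatenating coordinates. The graph was arbitrary, so this cone contains all the vertices of the cube $[1,1+\kappa/2]^{\binom n2}$, and hence the whole cube. By~\eqref{eq:kappa} and convexity,
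$$
1+\frac\kappa2\ge1+\frac{m_p}4\big((1+t)^p-1\big)\ge\Big(1+\frac{m_p}4t\Big)^p=(1+\tau)^p.
$$
This proves the first assertion. For the second, apply it to the metric $d^\theta$, where $\theta\in(0,1)$ is given by $\Phi^\theta=1+\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aspect}]
The upper bound is Proposition~\ref{prop:embedding} with $\Phi=2$, since $2/(1+\tau)\le2-\tau$.

For the lower bound we may assume that $n\ge3$. Let $k$ be the largest power of $2$ with $2k+1\le n$, so that $k\ge n/6$. Let $h$ be a $k\times k$ Hadamard matrix, multiplied by $-1$ if necessary so that the sum of its entries is nonnegative. Choose distinct elements $z,x_1,\ldots,x_k,y_1,\ldots,y_k$ of an $n$-point set. Put $d(x_i,y_j)=2$ when $h_{ij}=1$, and let all the other nonzero distances be $1$. The spectral norm of $h$ is $\sqrt k$. So Lemma~\ref{lem:obstruction} applies with $a=b=z$, $\gamma=1$ and $\eta=k^{-1/p}\le3n^{-1/p}$.
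\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

For the upper bound, we show that very few graphs have distortion at most $2-\delta$. Two standard facts will be used.

The first is the Sauer--Shelah lemma~\cite{Sau72,She72}. A family $\GG$ of subsets of an $N$-element set \emph{shatters} a set $E$ if every subset of $E$ is the intersection of $E$ with a member of $\GG$. The lemma says that if $\GG$ shatters no set of size greater than $s$, then $|\GG|\le\sum_{j\le s}\binom Nj$.

The second is that there is a universal $C_0\ge1$ such that a $k\times k$ matrix with independent mean-zero entries in $[-1,1]$ has spectral norm at most $C_0\sqrt k$ with positive probability; see~\cite[Theorem~4.4.5]{Ver18}.

\begin{proposition}\label{prop:count}
Fix $2<p<\infty$ and $\gamma,\delta\in(0,1)$. Let $\GG$ be the family of graphs on $\{1,\ldots,k\}$ whose $\{1,2\}$-metric $\MM$ satisfies $\cc_p(\MM)\le2-\delta$. Then
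\begin{equation}\label{eq:k large}
k>C_0^2\left(\frac{3^8K_p}{\gamma^3\delta}\right)^p\implies|\GG|\le\left(\frac2\gamma\right)^{\gamma k^2}.
\end{equation}
\end{proposition}

\begin{proof}
Identify a graph with its set of edges. Suppose that $\GG$ shatters a set $E$ of at least $\gamma k^2$ pairs. There is a partition $\{1,\ldots,k\}=P\cup Q$ that separates at least half of these pairs. View the separated pairs as a subset $E'$ of $P\times Q$.

By two applications of the Cauchy--Schwarz inequality, the number of quadruples $(a,i,b,j)\in P^2\times Q^2$ with $(a,b),(a,j),(i,b),(i,j)\in E'$ is at least $|E'|^4/(|P||Q|)^2\ge16|E'|^4/k^4$. We can therefore fix $(a,b)\in E'$ that extends to at least $16|E'|^3/k^4\ge2\gamma^3k^2$ such quadruples. At most $k$ of these have $i=a$ or $j=b$, and $k\ge\gamma^{-3}$. Hence, the set
$$
E''\eqdef\big\{(i,j)\in E':\ i\ne a,\ j\ne b,\ (i,b)\in E',\ (a,j)\in E'\big\}
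$$
has at least $\gamma^3k^2$ elements.

By choosing random signs, we find a $k\times k$ matrix $h$ that equals $\pm1$ on $E''$, vanishes elsewhere, and has spectral norm at most $C_0\sqrt k$. Replacing $h$ by $-h$ if necessary, we may assume that the sum of its entries is nonnegative.

No pair in $E''$ contains $a$ or $b$. Since $E$ is shattered, there is thus a graph in $\GG$ with the following two properties. Every pair in $E'$ that contains $a$ or $b$ is an edge, and a pair $(i,j)\in E''$ is an edge exactly when $h_{ij}=-1$. Put $x_i=i$ if $(i,b)\in E'$ and $x_i=a$ otherwise. Put $y_j=j$ if $(a,j)\in E'$ and $y_j=b$ otherwise. Lemma~\ref{lem:obstruction} applies to the $\{1,2\}$-metric of this graph, with $\gamma^3$ in place of $\gamma$ and $\eta=(C_0^2/k)^{1/p}$. It gives
$$
\delta\le\frac{3^8K_p}{\gamma^3}\left(\frac{C_0^2}{k}\right)^{1/p},
$$
contrary to the assumption on $k$.

So no such $E$ exists. With $N=\binom k2$, the Sauer--Shelah lemma now yields
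\begin{equation*}
|\GG|\le\sum_{j\le\gamma k^2}\binom Nj\le\gamma^{-\gamma k^2}(1+\gamma)^N\le\left(\frac2\gamma\right)^{\gamma k^2}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of~\eqref{eq:upper}]
Take $\gamma=(\e/24)^2$, so that $\gamma\log_2(2/\gamma)\le2\sqrt\gamma=\e/12$. Let $k$ be the least integer that exceeds $(2+\e)\log_2n+2$ and satisfies the hypothesis of~\eqref{eq:k large}. It suffices to show that $\RR_p(2-\delta,n)<k$, and we may assume that $k\le n$.

Consider the $\{1,2\}$-metric of a uniformly random graph on $n$ vertices. By Proposition~\ref{prop:count}, the expected number of $k$-point subsets $S$ with $\cc_p(S)\le2-\delta$ is at most
$$
n^k2^{\frac{\e k^2}{12}-\binom k2}=2^{\frac k2\left(2\log_2n+1-\left(1-\frac\e6\right)k\right)}<1.
$$
The last step uses $(1-\e/6)(2+\e)\ge2$ and $2(1-\e/6)>1$. Hence some graph has no such subset.
\end{proof}

The lower bound in~\eqref{eq:window} combines Proposition~\ref{prop:embedding} with a dichotomy of the kind established in~\cite{BLMNc}. We include a proof, since we need its dependence on $\delta$. The \emph{aspect ratio} of a finite metric space is the ratio of its largest and smallest nonzero distances.

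\begin{lemma}\label{lem:dichotomy}
Fix $k\ge2$ and $0<\delta\le\frac12$. Suppose that $(\MM,d)$ is an $n$-point metric space with $\delta\log n\ge39(\log k)^2$. Then $\MM$ has a $k$-point subset $S$ that either has aspect ratio at most $2+\delta$, or satisfies $\cc_p(S)\le\frac32$ for all $p\ge1$.
\end{lemma}

\begin{proof}
Say that two disjoint nonempty sets $P,Q\subseteq\MM$ are \emph{separated} if $d(P,Q)\ge4\max\{\diam P,\diam Q\}$. Define \emph{split} sets recursively: singletons are split, and so is the union of two separated split sets.

If $S=P\cup Q$ is such a union, then $\diam S\le\frac32d(P,Q)$. Setting $u(x,y)=\diam S$ for $x\in P$ and $y\in Q$, and continuing recursively, defines an ultrametric $u$ on $S$ with $d\le u\le\frac32d$. The function $u^p$ is a nonnegative combination of functions $\mathbf 1_{\{u\ge r\}}$, each of which indicates that two points lie in different parts of a partition. So $u$ embeds isometrically into $\ell_p$. It therefore suffices to find a split set with at least $k$ points, assuming that no $k$-point subset has aspect ratio at most $2+\delta$.

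Let $B\subseteq\MM$ have diameter $\Delta>0$. A maximal subset of $B$ whose pairwise distances are at least $\Delta/(2+\delta)$ has fewer than $k$ points. So $B$ can be partitioned into at most $k$ sets of diameter at most $\Delta/(1+\delta/2)$. Repeat this $T=\lceil11/\delta\rceil\le12/\delta$ times. As $(1+\delta/2)^T\ge100$, we obtain a partition of $B$ into at most $\Lambda\eqdef k^T$ pieces of diameter at most $\Delta/100$.

We claim that for every integer $j\ge0$, every $A\subseteq\MM$ with $|A|\ge(2k\Lambda)^j$ contains a split set of size at least $\min\{2^j,k\}$. This is clear for $j=0$. Let $j\ge1$ and $N=(2k\Lambda)^{j-1}$. If $A$ contains two separated sets of size at least $N$ each, then we are done by induction. Suppose that it does not.

Consider any $B\subseteq A$ with $|B|>\Lambda N$, and let $\Delta=\diam B$. Partition $B$ as above, and let $B'$ be the union of the pieces that have at least $N$ points. Then $|B'|\ge|B|-\Lambda N$. No two of these pieces are separated, so $\diam B'\le6\Delta/100$. Among two points of $B$ at distance $\Delta$, one is at distance at least $47\Delta/100$ from $B'$. Calling it $z$, we see that $\{z\}$ and $B'$ are separated.

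Since $|A|\ge2k\Lambda N$, we can repeat this step $k$ times, starting from $B_0=A$. We get sets $B_0\supseteq B_1\supseteq\cdots\supseteq B_k$ and points $z_i\in B_{i-1}$ such that $\{z_i\}$ and $B_i$ are separated. Then $\{z_1,\ldots,z_k\}$ is a split set of size $k$, which proves the claim.

Finally, take $j=\lceil\log_2k\rceil\le3\log k$. Because $2k\Lambda\le k^{13/\delta}$, we have $(2k\Lambda)^j\le n$, so the claim applies to $A=\MM$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
By~\cite{BFM86} we have $\RR_p(\alpha,n)\ge\RR_2(\alpha,n)\gtrsim_\alpha\log n$ for $\alpha>1$. Together with~\eqref{eq:upper}, this gives the assertion for fixed $\alpha\in(1,2)$. The upper bound in~\eqref{eq:window} is~\eqref{eq:upper} with $\e=\frac12$. Also, $\RR_p(2-\delta,n)\ge\RR_p(\frac32,n)\gtrsim\log n$ when $\delta\le\frac12$.

It remains to show that $\RR_p(2-\delta,n)\gtrsim_p\delta^{-p}$ in the range of~\eqref{eq:window}. Let
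$$
k\eqdef\left\lfloor\left(\frac{m_p}{6\delta}\right)^p\right\rfloor.
$$
If $k<2$, then $\delta^{-p}\lesssim_p1$ and there is nothing to prove. Otherwise, $k\gtrsim_p\delta^{-p}$ and $\log k\le p\log\log n$. Since $\delta\log n\ge(\log\log n)^3$, the hypothesis of Lemma~\ref{lem:dichotomy} holds once $\log\log n\ge39p^2$. So every $n$-point metric space has a $k$-point subset $S$ that either satisfies $\cc_p(S)\le\frac32\le2-\delta$, or has aspect ratio at most $2+\delta$. In the latter case, Proposition~\ref{prop:embedding} gives
\begin{equation*}
\cc_p(S)\le\frac{2+\delta}{1+\frac14m_pk^{-1/p}}\le\frac{2+\delta}{1+\frac32\delta}\le2-\delta.\qedhere
\end{equation*}
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also describes the passage from $\ell_p$ to $\ell_\infty$. Every $k$-point metric space embeds isometrically into $\ell_\infty^k$, and hence into $\ell_p$ with distortion $k^{1/p}$. Thus $\RR_p(\alpha,n)\ge\min\{n,\lfloor\alpha^p\rfloor\}$. Combining this with~\cite{BFM86} and~\eqref{eq:upper}, we get that for every $\alpha\in(1,2)$, uniformly over $p\ge3$ and $n\ge3$,
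$$
\log\RR_p(\alpha,n)\asymp_\alpha\log\log n+\min\{p,\log n\}.
$$
So, below distortion $2$, subsets of polynomial size are guaranteed exactly when $p$ is at least of order $\log n$.
\end{remark}

\begin{remark}\label{rem:stable}
Here is the compactness argument that was mentioned in the Introduction; we have not seen it recorded. Consider points $x_1,y_1,x_2,y_2,\ldots$ with $d(x_i,y_j)=2$ for $i<j$, all the other nonzero distances being $1$. Suppose that all finite subsets of this space embed into $\ell_p$ with distortion $\alpha<2$. Then the whole space embeds with distortion $\alpha$ into an ultrapower of $\ell_p$, which is an $L_p$ space. Along ultrafilters, the images satisfy
$$
\lim_i\lim_j\|x_i-y_j\|_p\ge\frac2\alpha>1\ge\lim_j\lim_i\|x_i-y_j\|_p.
$$
This contradicts the theorem of Krivine and Maurey~\cite{KM81} that such iterated limits agree for bounded sequences in $L_p$. So some finite $\{1,2\}$-metric has distortion greater than $\alpha$. The random graph argument of~\cite[Section~2]{BLMNb} then gives $\RR_p(\alpha,n)\lesssim_{p,\alpha}\log n$, with an unspecified constant.
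\end{remark}

\begin{remark}\label{rem:schatten}
The reduction to scalars in the proof of Theorem~\ref{thm:interpolation} has no substitute in $\mathsf S_p$ for $p>2$. Fix a graph on $\{1,\ldots,n\}$, and let
$$
\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\zeta=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
Let $u_i$ be the tensor product of $n$ matrices that has $\sigma$ in position $i$, has $\zeta$ in each position $j<i$ with $j\sim i$, and has the identity elsewhere. Each $u_i$ is a self-adjoint unitary. For $i\ne j$, the product $u_iu_j$ has trace zero, and $u_i,u_j$ anticommute if $i\sim j$ and commute otherwise.

If $i\sim j$, then all the singular values of $u_i-u_j$ equal $\sqrt2$. If not, then half of them equal $2$ and the rest vanish. The two corresponding distances in $\mathsf S_p$ have ratio $2^{1/2-1/p}$. So every finite $\{1,2\}$-metric embeds into $\mathsf S_p$ with distortion at most $2^{1/2+1/p}<2$. In the other direction, the $\mathsf S_p$ version of~\eqref{eq:roundness} shows that $\mathsf K_{n,n}$ requires distortion at least $2^{2/p}(1-1/n)^{1/p}$.
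\end{remark}

\begin{thebibliography}{99}

\bibitem{BLMNa} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. On metric Ramsey-type phenomena. \emph{Ann. of Math. (2)}, 162(2):643--709, 2005.

\bibitem{BLMNb} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. Some low distortion metric Ramsey problems. \emph{Discrete Comput. Geom.}, 33(1):27--41, 2005. arXiv:math/0406358.

\bibitem{BLMNc} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. On metric Ramsey-type dichotomies. \emph{J. London Math. Soc. (2)}, 71(2):289--303, 2005.

\bibitem{BFM86} J.~Bourgain, T.~Figiel and V.~Milman. On Hilbertian subsets of finite metric spaces. \emph{Israel J. Math.}, 55(2):147--152, 1986.

\bibitem{Gur01} L.~Gurvits. A note on a scale-sensitive dimension of linear bounded functionals in Banach spaces. \emph{Theoret. Comput. Sci.}, 261(1):81--90, 2001.

\bibitem{KM81} J.-L.~Krivine and B.~Maurey. Espaces de Banach stables. \emph{Israel J. Math.}, 39(4):273--295, 1981.

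\bibitem{Leh66} E.~L.~Lehmann. Some concepts of dependence. \emph{Ann. Math. Statist.}, 37:1137--1153, 1966.

\bibitem{NO} A.~Naor and K.~Oleszkiewicz. Moments of the distance between independent random vectors. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2266. Springer, 2020. Numbering follows the arXiv version of May 2019.

\bibitem{Sau72} N.~Sauer. On the density of families of sets. \emph{J. Combin. Theory Ser. A}, 13:145--147, 1972.

\bibitem{She72} S.~Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. \emph{Pacific J. Math.}, 41:247--261, 1972.

\bibitem{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
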